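\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{\bf Theorem}[section]
\newtheorem{lemma}{\bf Lemma}[section]
\newtheorem{thmx}{Theorem}
\renewcommand{\thethmx}{\Alph{thmx}}
\newtheorem*{main}{Main Theorem}
\newtheorem*{conj}{Conjecture}
\theoremstyle{definition}
\newtheorem{defi}{\bf Definition}[section]
\newtheorem{remark}{\bf Remark}[section]
\newtheorem{example}{\bf Example}[section]
\numberwithin{equation}{section}

\newcommand{\PP}{\mathbb{P}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\x}{\mathbf{x}}
\newcommand{\y}{\mathbf{y}}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\codim}{codim}
\DeclareMathOperator{\Prob}{Prob}

\begin{document}

\title{\bf Wirsing's Theorem in Higher Dimensions}
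\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

{\bf Abstract:} Let $X$ be a nonsingular projective variety of dimension $n$ over a number field, let $A$ be an ample divisor, and consider the points of $X$ of degree at most $\delta$. Approximation theorems for such points are usually deduced from the symmetric power of $X$. We prove a form of the subspace theorem which applies on $X$ itself. For approximation to points it gives the exponent $\frac{n+1}{n}(\delta/A^n)^{1/n}$, which is optimal for every $(X,A)$ and infinitely many $\delta$. For arbitrary hyperplanes in $\PP^n$ it gives an exponent at most $2\delta n$, which determines the exponent in Schlickewei's problem up to a factor less than $2$. It also proves Levin's conjecture on integral points of bounded degree, with its sharp bound, for ample curves without common components on a nonsingular surface.

\section{Introduction}

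Roth's theorem \cite{Roth} has two classical extensions, one to approximants of bounded degree and one to higher dimension. The first goes back to Wirsing \cite{Wir}. We state it with all conjugates of the approximant taken into account (see \cite{RWo,Voj}); the notation is explained right afterwards.

\begin{thmx}[Wirsing's theorem]\label{thma}
Let $a_1,\ldots,a_q\in\PP^1(k)$ be distinct and let $\varepsilon>0$. Then, for all but finitely many $P\in\PP^1(k,\delta)$,
$$\sum_{j=1}^q m_S(a_j,P)\le(2\delta+\varepsilon)h(P).$$
\end{thmx}

Throughout, $k$ is a number field, $S$ is a finite set of places of $k$, and $\delta$ is a positive integer. Varieties are geometrically irreducible. Varieties, divisors and sections are defined over $k$. For a variety $X$ we set
$$X(k,\delta):=\{P\in X(\bar k)\mid [k(P):k]\le\delta\}.$$
For a place $w$ of a number field $F$, let $|\cdot|_w$ be the absolute value extending the usual one on $\QQ$, and put $d_w=[F_w:\QQ_w]/[F:\QQ]$. If $P\in\PP^n(F)$ has coordinates $\x=(x_0,\ldots,x_n)$ and $H$ is the hyperplane defined by a linear form $l$, the height and the Weil function are
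$$h(P)=\sum_wd_w\log\|\x\|_w,\qquad \lambda_{H,w}(P)=\lambda_{l,w}(P)=\log\frac{\|\x\|_w}{|l(\x)|_w},$$
where $\|\x\|_w=\max_i|x_i|_w$. More generally, $h_L$ is the absolute height attached to a divisor $L$, and $\lambda_{Y,w}$ is the Weil function of a closed subscheme $Y$ (see \cite{Sil}). For a section $s$, we write $\lambda_{s,w}$ for the Weil function of its divisor. The \textbf{proximity function} is
$$m_S(Y,P)=\sum_{w|S}d_w\lambda_{Y,w}(P),$$
where $w$ runs over the places of $k(P)$ above $S$. Such sums do not change when $k(P)$ is replaced by a larger field. We may therefore enlarge $k$ whenever this is convenient.

The second extension of Roth's theorem is due to Schmidt \cite{Schm} and Schlickewei \cite{Schl77}; see \cite[Chapter 7]{BG}.

\begin{thmx}[Subspace theorem]\label{thmb}
Let $H_1,\ldots,H_q$ be hyperplanes in $\PP^n$ and let $\varepsilon>0$. Then, for all $P\in\PP^n(k)$ outside a finite union of hyperplanes defined over $k$,
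$$\sum_{v\in S}d_v\max_J\sum_{j\in J}\lambda_{H_j,v}(P)\le(n+1+\varepsilon)h(P).$$
Here $J$ ranges over the sets of indices for which the $H_j$, $j\in J$, are linearly independent.
\end{thmx}

Schlickewei \cite{Schl03} conjectured that the two theorems have a common generalization, with some exponent depending only on $n$ and $\delta$. Levin \cite{Lev14} proved that such an exponent exists.

\begin{thmx}[Levin]\label{thmc}
There is a number $C(n,\delta)$ with the following property. For each $v\in S$, let $H_{0,v},\ldots,H_{n,v}$ be hyperplanes of $\PP^n$ in general position, and let $\varepsilon>0$. Then, for all $P\in\PP^n(k,\delta)$ outside a finite union of hyperplanes,
$$\sum_{v\in S}\sum_{w|v}d_w\sum_{i=0}^n\lambda_{H_{i,v},w}(P)\le(C(n,\delta)+\varepsilon)h(P).$$
\end{thmx}

\begin{remark}
Levin regards a point of degree $\delta$ as a rational point of a symmetric power, and his exponent has order $(\delta n)^2$. See \cite{Zhao} for a refinement. Inequalities of Nochka type for divisors (\cite{HL}, and in sharp form \cite{RWa}) lead to linear exponents when all the hyperplanes together are in general position. That hypothesis is not available when the hyperplanes vary with the place. As far as we know, the order of magnitude of the exponent in Theorem \ref{thmc} has remained open.
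\end{remark}

When the targets are points, the case $\delta=1$ is understood on every variety, by the work of McKinnon and Roth \cite{MR} (see also \cite{RV}).

\begin{thmx}\label{thmd}
Let $A$ be an ample divisor on a nonsingular projective variety $X$ of dimension $n$, let $p_1,\ldots,p_q\in X(k)$ be distinct, and let $\varepsilon>0$. Then, for all $P\in X(k)$ outside a proper Zariski closed set,
$$\sum_{j=1}^qm_S(p_j,P)\le\Big(\frac{n+1}{n}(A^n)^{-1/n}+\varepsilon\Big)h_A(P).$$
\end{thmx}

For points of bounded degree on curves, the corresponding inequality follows from \cite{Voj}; see \cite{ST,LevW}. It implies that a curve with more than $2\delta$ points at infinity has only finitely many integral points of degree at most $\delta$. Here a set of algebraic points outside an effective divisor $D$ is called \textbf{$(D,S)$-integral} if $m_S(D,P)=h_D(P)+O(1)$ on it. In \cite[Section 5]{Lev09}, Levin proposed the following extension.

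\begin{conj}[Levin]
Let $D_1,\ldots,D_r$ be ample effective divisors on a projective variety $X$, at most $m$ of which pass through any point, and let $D=D_1+\cdots+D_r$. If $r>2\delta m$, then every $(D,S)$-integral subset of $X(k,\delta)$ is finite.
\end{conj}

For $\delta=1$, the main results on divisors with proper intersections are those of Corvaja and Zannier \cite{CZ}, Levin \cite{Lev09} and Autissier \cite{Aut}. They do not pass to larger $\delta$ by way of the symmetric power, because proper intersection is lost on its subvarieties.

Our aim is to treat these three questions by a single method, which avoids symmetric powers. Put
\begin{equation}\label{eq1.1}
c_{n,\delta}:=\Big(\delta\int_0^{1/\delta}\big(1-(1-s)^{1/n}\big)\,ds\Big)^{-1}.
\end{equation}
The integrand is increasing and is at least $s/n$. Hence
$$c_{1,\delta}=2\delta,\qquad c_{n,1}=n+1,\qquad n+1\le c_{n,\delta}\le2\delta n.$$

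\begin{main}
Let $X$ be a nonsingular projective variety of dimension $n\ge1$, and let $\varepsilon>0$.

(i) (Hyperplanes) Let $H_1,\ldots,H_q$ be arbitrary hyperplanes in $\PP^n$, and let $J$ range as in Theorem \ref{thmb}. Then, for all $P\in\PP^n(k,\delta)$ outside a finite union of hyperplanes,
\begin{equation}\label{eq1.2}
\sum_{w|S}d_w\max_J\sum_{j\in J}\lambda_{H_j,w}(P)\le(c_{n,\delta}+\varepsilon)h(P).
\end{equation}

(ii) (Points) Let $A$ be an ample divisor on $X$, and let $p_1,\ldots,p_q\in X(k)$ be distinct. Then, for all $P\in X(k,\delta)$ outside a proper Zariski closed set,
\begin{equation}\label{eq1.3}
\sum_{j=1}^qm_S(p_j,P)\le\Big(\frac{n+1}{n}\Big(\frac{\delta}{A^n}\Big)^{1/n}+\varepsilon\Big)h_A(P).
\end{equation}

(iii) (Integral points) Let $D_1,\ldots,D_r$ be ample effective divisors on $X$ with sum $D$. Assume that any $n$ of them intersect properly, that at most $m$ of them pass through any point, and that $r>2\delta m$. Then no $(D,S)$-integral subset of $X(k,\delta)$ is Zariski dense. If $n=2$, every such subset is finite.
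\end{main}

\begin{remark}
The constant in (ii) is optimal whenever $\delta=e^nA^n$ with $eA$ very ample, and so it is asymptotically optimal as $\delta\to\infty$ (Example \ref{ex3.2}). On a surface, the hypothesis of proper intersection in (iii) means that no two of the $D_j$ have a common component, and the bound $2\delta m$ for finiteness is optimal (Example \ref{ex3.1}). Part (i) contains Theorems \ref{thma}, \ref{thmb} and \ref{thmc}, and it fails for every constant smaller than $\delta(n+1)$ (Example \ref{ex3.1}).

Two things are not settled here. We do not find the exact constant in (i) when $n,\delta\ge2$. Nor do we prove the finiteness in Levin's conjecture when $n\ge3$, when $X$ is singular, or when the divisors have common components.
\end{remark}

For (i) we follow the plan that Yan and Yu \cite{YY} used for Cartan's conjecture with moving hypersurfaces. One does not assume algebraic nondegeneracy. One passes to the Zariski closure, filters its homogeneous coordinate ring, applies a linear theorem in large degree, and bounds the result independently of the closure. For the last step we use semistability in the sense of Faltings and W\"ustholz \cite{FW}. For (ii) and (iii) we use the filtrations of Autissier \cite{Aut} and of Ru and Vojta \cite{RV}.

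The new ingredient is the linear theorem, Lemma \ref{lemma3.2}. It says that Theorem \ref{thmb} holds for points of degree at most $\delta$, provided that the mean of the Weil functions of a basis is replaced by the mean of the smallest fraction $1/\delta$ of them.

\section{Preliminaries on filtered vector spaces}

Let $U\ne0$ be a finite-dimensional vector space over $k$. A \textbf{filtration} of $U$ is a function $\chi:U\to\RR\cup\{\infty\}$ which is infinite only at $0$, and for which every set $\{\chi\ge t\}$ is a subspace. A basis is \textbf{adapted} to $\chi$ if each of these subspaces is spanned by a part of it. The values of $\chi$ on an adapted basis are the \textbf{jumps} of $\chi$. We shall use two elementary facts. After sorting, the jumps are termwise at least as large as the values of $\chi$ on any basis. Any two filtrations have a common adapted basis.

Filtrations restrict to subspaces. On a quotient, the value of a class is the maximum of $\chi$ over that class. On $U^{\otimes N}$, the products of vectors of an adapted basis form an adapted basis, and their values are obtained by adding.

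Suppose that we are given finitely many filtrations $\chi_\iota$ of $U$ and numbers $\omega_\iota>0$. The \textbf{slope} of $U$ is
$$\mu(U)=\sum_\iota\omega_\iota\cdot(\text{mean of the jumps of }\chi_\iota).$$
We call $U$ \textbf{semistable} if no nonzero subspace has larger slope, or equivalently if no nonzero quotient has smaller slope. The slopes of the subspaces of $U$ take finitely many values, and a subspace of maximal slope is semistable.

\begin{lemma}[{\cite[Section 4]{FW}}]\label{lemma2.1}
If $U$ is semistable, then $U^{\otimes N}$ is semistable, of slope $N\mu(U)$.
\end{lemma}

For a bounded random variable $G$, we define the \textbf{lower mean}
\begin{equation}\label{eq2.1}
\tau(G):=\max_{b\in\RR}\big\{b-\delta\,\EE(b-G)^+\big\},
\end{equation}
where $x^+=\max\{x,0\}$. It is the mean of the lowest fraction $1/\delta$ of the values of $G$, written in the variational form of \cite{RU}. The maximum is attained at some $b$ between $\inf G$ and $\sup G$. It is immediate from (\ref{eq2.1}) that $\tau$ is monotone and that
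\begin{equation}\label{eq2.2}
\tau(aG+c)=a\tau(G)+c\quad(a\ge0),\qquad \tau(G+G')\ge\tau(G)+\tau(G').
\end{equation}
If $G\ge0$ and $b\ge 0$, then $\EE(b-G)^+=\int_0^b\Prob(G<t)\,dt$. Therefore
\begin{equation}\label{eq2.3}
\tau(G)=\int_0^\infty\big(1-\delta+\delta\Prob(G\ge t)\big)^+dt.
\end{equation}
A finite list of real numbers is regarded as a random variable with equal probabilities. For a filtration $\chi$, we write $\tau(\chi)$ for the lower mean of its jumps. Taking a basis adapted to both $\chi'$ and $\chi''$, we see that
\begin{equation}\label{eq2.4}
\chi\ge\chi'+\chi''\quad\text{implies}\quad\tau(\chi)\ge\tau(\chi')+\tau(\chi'').
\end{equation}

Next, we recall the asymptotic behavior of the jumps on a graded ring. Convex bodies carry the normalized Lebesgue measure.

\begin{lemma}[{\cite[Theorem 1.11]{BC}}]\label{lemma2.2}
Let $R=\bigoplus_NR_N$ be the homogeneous coordinate ring of a projective variety of dimension $\ell$. Let $\chi$ be a filtration on each $R_N$ such that $\chi(ss')\ge\chi(s)+\chi(s')$, and $0\le\chi\le CN$ on $R_N\setminus\{0\}$ for some constant $C$. Then the distribution of the jumps of $\chi/N$ on $R_N$ converges weakly, as $N\to\infty$, to the distribution of a bounded concave function $G\ge0$ on a convex body in $\RR^\ell$.
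\end{lemma}

For $\ell=0$ the body is a point and $G$ is a constant.

\begin{lemma}\label{lemma2.3}
Let $G\ge0$ be a bounded concave function on a convex body of dimension at most $n$. Then
$$\tau(G)\ge\frac{n+1}{c_{n,\delta}}\,\EE G.$$
\end{lemma}

\begin{proof}[{\bf Proof of Lemma \ref{lemma2.3}}]
If $\delta=1$ or $G$ is constant, then $\tau(G)=\EE G$ and we are done. Otherwise put $f(t)=\Prob(G\ge t)$. By the Brunn--Minkowski inequality, $f^{1/n}$ is concave on $[0,\sup G)$. It is nonincreasing, and $f(0)=1$. Let
$$b=\sup\{t\mid f(t)\ge1-1/\delta\}>0,$$
and choose $a>b$ such that $g(t)=((1-t/a)^+)^n$ satisfies $g(b)=1-1/\delta$. By concavity, $f\ge g$ on $[0,b)$. We also have $f\le g$ on $(b,\infty)$. This is clear if $b=\sup G$, and otherwise it follows from concavity and $f(b)=g(b)$.

Put $\eta=\int_0^b(f-g)\,dt\ge0$. By (\ref{eq2.3}), an integration by parts and the substitution $s=1-g(t)$,
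$$\tau(G)=\int_0^b(1-\delta+\delta g)\,dt+\delta\eta=\frac{a}{c_{n,\delta}}+\delta\eta.$$
On the other hand, $\EE G=\int_0^\infty f\,dt\le\frac{a}{n+1}+\eta$. Since $(n+1)/c_{n,\delta}\le1$, the lemma follows.
\end{proof}

Finally, let $D_j$, $j\in J$, be effective divisors on a nonsingular variety $X$. They \textbf{intersect properly} if, for each nonempty $I\subset J$, every component of $\bigcap_{j\in I}D_j$ has codimension $\sharp I$. For $\mathbf c\in\RR_{\ge0}^J$ and $t\in\RR$, consider the ideal sheaf
$$\mathcal I(\mathbf c,t)=\sum_{\mathbf a\in\ZZ_{\ge0}^J,\ \mathbf a\cdot\mathbf c\ge t}\mathcal O_X\Big(-\sum_{j\in J}a_jD_j\Big).$$

\begin{lemma}[{\cite[Section 3]{Aut}}, see also {\cite[Section 6]{RV}}]\label{lemma2.4}
If the $D_j$, $j\in J$, intersect properly, then
$$\mathcal I(\mathbf c,t)\cap\mathcal I(\mathbf c',t')\subset\mathcal I(\mathbf c+\mathbf c',t+t').$$
\end{lemma}

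\section{Proof of the Main Theorem}

Weil functions are bounded from below at the places above a fixed finite set. So we can assume that $S$ contains the archimedean places.

We begin by constructing linear maps from a field of bounded degree down to $k$. The essential point is that their norms do not involve the discriminant of that field.

\begin{lemma}\label{lemma3.1}
There is a constant $C$, depending only on $k$, $S$ and $\delta$, with the following property. Let $[F:k]\le\delta$ and $g=[F:\QQ]$. For each place $w$ of $F$ let $r_w>0$, with $r_w=1$ for almost all $w$, and put $\rho=\sum_wd_w\log r_w$. Set $\rho_v=\rho$ for archimedean $v$ and $\rho_v=0$ for finite $v$. Then there are $k$-linear maps $T_1,\ldots,T_g:F\to k$, with no common nonzero kernel, such that for all $y\in F$ and all $j$:

(i) if $v\notin S$ and $|y|_w\le r_w$ for all $w|v$, then $|T_j(y)|_v\le1$;

(ii) if $v\in S$, then $|T_j(y)|_v\le C\exp(\rho_v)\max_{w|v}|y|_w/r_w$.
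\end{lemma}

\begin{proof}[{\bf Proof of Lemma \ref{lemma3.1}}]
The fractional ideal
$$\mathfrak a=\{y\in F\mid |y|_w\le r_w\text{ for all finite }w\}$$
is a lattice in $F\otimes_\QQ\RR$. We give this space the norm $\|y\|=\max_{w|\infty}|y|_w/r_w$. For $0\ne y\in\mathfrak a$, the product formula gives $0\le\rho+\log\|y\|$. Thus the first minimum of $\mathfrak a$ is at least $\exp(-\rho)$.

For the pairing $\Tr_{F/\QQ}(ay)$, let $\mathfrak a^*\subset F$ be the dual lattice. The dual norm is
$$\|a\|^*=\sum_{\sigma:F\to\mathbb C}|\sigma(a)|\,r_{w(\sigma)},$$
where $w(\sigma)$ is the place defined by $\sigma$. By Mahler's transference theorem \cite[Chapter VIII]{Cas}, the product of the first minimum of $\mathfrak a$ and the last minimum of $\mathfrak a^*$ is at most $g!$. Hence $\mathfrak a^*$ contains a $\QQ$-basis $a_1,\ldots,a_g$ of $F$ with $\|a_j\|^*\le g!\exp(\rho)$. Define
$$T_j(y)=\Delta_k\Tr_{F/k}(a_jy),$$
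where $\Delta_k$ is the discriminant of $k$. These maps have no common nonzero kernel, because the trace form is nondegenerate. The bound for $\|a_j\|^*$ gives (ii) for archimedean $v$.

If $y\in\mathfrak a$, then $\Tr_{F/k}(a_jy)$ lies in the inverse different of $k$, so $T_j(y)\in\mathcal O_k$. Now let $v$ be finite and suppose that $|y|_w\le r_w$ for all $w|v$. There is $u\in\mathcal O_k$ with $|u|_v=1$ and $uy\in\mathfrak a$, and therefore $|T_j(y)|_v\le1$. This proves (i). For finite $v\in S$, (ii) follows in the same way after multiplying $y$ by a suitable power of the rational prime below $v$.
\end{proof}

\begin{lemma}\label{lemma3.2}
Let $\mathcal B$ be a finite set of bases of the space of linear forms in $M$ variables over $k$, and let $\varepsilon>0$. Then, for all $P\in\PP^{M-1}(k,\delta)$ outside a finite union of hyperplanes defined over $k$,
$$\sum_{w|S}d_w\max_{B\in\mathcal B}\tau\big((\lambda_{l,w}(P))_{l\in B}\big)\le(1+\varepsilon)h(P)+O(1).$$
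\end{lemma}

\begin{proof}[{\bf Proof of Lemma \ref{lemma3.2}}]
The case $M=1$ is trivial, so let $M\ge2$. Consider the subspaces spanned by subsets of the bases in $\mathcal B$, together with all their intersections. They are finite in number. For each chain of such subspaces, fix a basis adapted to the chain. Let $\mathcal L$ be the finite set of all forms in these bases and in the members of $\mathcal B$.

Apply Theorem \ref{thmb} to $\mathcal L$, with a number $\varepsilon'>0$ to be chosen later. Let $f_1,\ldots,f_u$ be linear forms over $k$ which define its exceptional hyperplanes; we include the forms of $\mathcal L$ among them. Let $P$ be a point of degree at most $\delta$ at which no $f_i$ vanishes. Put $F=k(P)$ and choose coordinates $\x\in F^M$ for $P$. All implied constants below are independent of $P$.

For each $w|S$, choose $B_w\in\mathcal B$ and $b_w\in\RR$ at which the maxima are attained. We must bound
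\begin{equation}\label{eq3.1}
\Lambda:=\sum_{w|S}d_w\Big(b_w-\frac{\delta}{M}\sum_{l\in B_w}\big(b_w-\lambda_{l,w}(P)\big)^+\Big).
\end{equation}
We take $b_w$ between the least and the greatest of the $\lambda_{l,w}(P)$, $l\in B_w$. Since $-O(1)\le d_w\lambda_{l,w}(P)\le h(P)+O(1)$, we have
\begin{equation}\label{eq3.2}
|b_w|\le\delta[k:\QQ]\,h(P)+O(1).
\end{equation}

We first replace $P$ by a rational point. Put $r_w=\|\x\|_w\exp(-b_w)$ for $w|S$, and $r_w=\|\x\|_w$ for the other places. Then
\begin{equation}\label{eq3.3}
\sum_{v\in S}d_v\rho_v=\rho=h(P)-\sum_{w|S}d_wb_w.
\end{equation}
Let $T_1,\ldots,T_g$ be given by Lemma \ref{lemma3.1}. As $f_i(\x)\ne0$ for all $i$,
$$\prod_{i=1}^u\Big(\sum_{j=1}^gz_jT_j(f_i(\x))\Big)$$
is a nonzero polynomial of degree $u$ in $z_1,\ldots,z_g$. It is therefore nonzero at some point of $\{0,\ldots,u\}^g$. With these values of the $z_j$, set $T=\sum_jz_jT_j$, and let $\y\in k^M$ be obtained by applying $T$ to each coordinate of $\x$.

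For every linear form $l$ over $k$ we have $l(\y)=T(l(\x))$. In particular, no $f_i$ vanishes at $\y$. The map $T$ satisfies (i) and (ii) of Lemma \ref{lemma3.1}, with a larger constant. Hence $\|\y\|_v\le1$ for $v\notin S$, and by (\ref{eq3.2}) and (\ref{eq3.3}),
$$h(\y)\le\sum_{v\in S}d_v\log\|\y\|_v\le C_1h(P)+O(1),$$
where $C_1$ depends only on $k$, $S$ and $\delta$. Thus, for any bases $l_{v,1},\ldots,l_{v,M}$ taken from $\mathcal L$, Theorem \ref{thmb} gives
\begin{equation}\label{eq3.4}
\sum_{v\in S}d_v\sum_{i=1}^M\log|l_{v,i}(\y)|_v\ge-\varepsilon'C_1h(P)-O(1).
\end{equation}

Now we choose these bases. For $v\in S$ and $t\ge0$, set
$$E_v(t)=\bigcap_{w|v}\operatorname{span}\{l\in B_w\mid\lambda_{l,w}(P)\ge b_w-t\}.$$
These subspaces increase with $t$ and exhaust the space of linear forms. Let $l_{v,1},\ldots,l_{v,M}\in\mathcal L$ be the basis attached to this chain, and let $t_{v,i}$ be the least $t\ge0$ with $l_{v,i}\in E_v(t)$. The codimension of an intersection is at most the sum of the codimensions. So
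\begin{equation}\label{eq3.5}
\sum_{i=1}^Mt_{v,i}=\int_0^\infty\codim E_v(t)\,dt\le\sum_{w|v}\sum_{l\in B_w}\big(b_w-\lambda_{l,w}(P)\big)^+.
\end{equation}
The coefficients of $l_{v,i}$ in the basis $B_w$ belong to a fixed finite set. By the definition of $E_v(t)$, we get $|l_{v,i}(\x)|_w=O(r_w\exp(t_{v,i}))$ for every $w|v$. Lemma \ref{lemma3.1}(ii) then yields
\begin{equation}\label{eq3.6}
\log|l_{v,i}(\y)|_v\le\rho_v+t_{v,i}+O(1).
\end{equation}
Note that $d_v\le\delta d_w$ whenever $w|v$. Combining (\ref{eq3.3}), (\ref{eq3.5}) and (\ref{eq3.6}) with (\ref{eq3.1}), we obtain
$$\sum_{v\in S}d_v\sum_{i=1}^M\log|l_{v,i}(\y)|_v\le M\big(h(P)-\Lambda\big)+O(1).$$
Together with (\ref{eq3.4}), this proves the lemma if we take $\varepsilon'=\varepsilon/C_1$.
\end{proof}

It is convenient to use Lemma \ref{lemma3.2} along sequences. Let $Y$ be a projective variety of positive dimension, and let $L$ be a big Cartier divisor on $Y$. A sequence $(P_\nu)$ in $Y(k,\delta)$ is \textbf{generic} if each proper Zariski closed subset of $Y$ contains only finitely many of its terms. Every Zariski dense subset of $Y(k,\delta)$ contains such a sequence. Along it, $h_L(P_\nu)\to\infty$ and all Weil functions are $O(h_L(P_\nu))$, by Kodaira's lemma and Northcott's theorem.

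After passing to a subsequence, all the $P_\nu$ have the same degree $e\le\delta$. For each $v\in S$, list the places $w|v$ of $F=k(P_\nu)$, repeating $w$ exactly $[F_w:k_v]$ times. The resulting lists are indexed by $\iota=(v,\sigma)\in S\times\{1,\ldots,e\}$. We write $\lambda_{s,\iota}(P_\nu)$ for the Weil function at the place with index $\iota$, and we put $\omega_\iota=d_v/e$. In this notation, $\sum_{w|S}d_w$ becomes $\sum_\iota\omega_\iota$.

\begin{lemma}\label{lemma3.3}
Let $(P_\nu)$ be as above and let $0\ne U\subset H^0(Y,NL)$ be a subspace. For each $\iota$, let $\chi_\iota$ be a filtration of $U$ such that
\begin{equation}\label{eq3.7}
\liminf_{\nu\to\infty}\frac{\lambda_{s,\iota}(P_\nu)}{h_L(P_\nu)}\ge\chi_\iota(s)\quad\text{for all }s\in U\setminus\{0\}.
\end{equation}
Then $\sum_\iota\omega_\iota\tau(\chi_\iota)\le N$.
\end{lemma}

\begin{proof}[{\bf Proof of Lemma \ref{lemma3.3}}]
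A basis $s_1,\ldots,s_M$ of $U$ defines a rational map $\phi$ from $Y$ to $\PP^{M-1}$, and each $s\in U$ corresponds to a linear form $l_s$. For $P$ outside the base locus, put $\gamma_w=\min_i\lambda_{s_i,w}(P)$. Then
$$\lambda_{s,w}(P)=\lambda_{l_s,w}(\phi(P))+\gamma_w+O(1),\qquad
h(\phi(P))+\sum_{w|S}d_w\gamma_w\le Nh_L(P)+O(1),$$
and $\gamma_w\ge-O(1)$ for $w|S$.

Apply Lemma \ref{lemma3.2} to $\phi(P_\nu)$, where $\mathcal B$ contains one adapted basis for each $\chi_\iota$. Since the sequence is generic, $\phi(P_\nu)$ avoids the exceptional hyperplanes for large $\nu$. By (\ref{eq2.2}), (\ref{eq3.7}) and the monotonicity of $\tau$,
$$\Big(\sum_\iota\omega_\iota\tau(\chi_\iota)-o(1)\Big)h_L(P_\nu)\le(1+\varepsilon)Nh_L(P_\nu)+O(1).$$
Let $\nu\to\infty$ and then $\varepsilon\to0$.
\end{proof}

\begin{proof}[{\bf Proof of (i)}]
After adding the coordinate hyperplanes, we can let $J$ range over the sets with $n+1$ elements only. This changes the left-hand side of (\ref{eq1.2}) by a quantity bounded from below.

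Suppose that (i) is false. There are countably many hyperplanes over $\bar k$. So we can find a sequence of distinct points $P_\nu\in\PP^n(k,\delta)$ violating (\ref{eq1.2}), with only finitely many terms on any hyperplane. Let $Y\subset\PP^n_{\bar k}$ be minimal among the closed sets that contain infinitely many terms, and discard the terms outside $Y$. Then $Y$ is irreducible, it lies in no hyperplane, and the sequence is generic in $Y$. We enlarge $k$ so that $Y$ is defined over $k$, and we take for $L$ a hyperplane section.

Let $V$ be the space of linear forms over $k$. Passing to a subsequence, we can assume that for each $\iota$ the maximum in (\ref{eq1.2}) is attained at a fixed basis $B_\iota$ of $V$, and that the limits
$$\chi_\iota(l)=\lim_{\nu\to\infty}\frac{\lambda_{l,\iota}(P_\nu)}{h(P_\nu)}\ge0,\qquad l\in B_\iota,$$
exist. Extend $\chi_\iota$ to the filtration of $V$ to which $B_\iota$ is adapted. The failure of (\ref{eq1.2}) implies that $(n+1)\mu(V)\ge c_{n,\delta}+\varepsilon$. Let $V'\subset V$ be a nonzero subspace of maximal slope. It is semistable, and
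\begin{equation}\label{eq3.8}
(n+1)\mu(V')\ge c_{n,\delta}+\varepsilon.
\end{equation}

Denote by $R_N$ the image of $(V')^{\otimes N}$ in $H^0(Y,NL)$. It is nonzero, because $Y$ lies in no hyperplane. The ring $\bigoplus_NR_N$ is the homogeneous coordinate ring of the closure of a linear projection of $Y$, which is a variety of dimension at most $n$. Let $\chi_{\iota,N}$ be the quotient filtration on $R_N$.

These filtrations satisfy the hypotheses of Lemma \ref{lemma2.2}. Let $G_\iota$ be the resulting concave functions. By Lemma \ref{lemma2.1}, $\mu(R_N)\ge N\mu(V')$, and so
\begin{equation}\label{eq3.9}
\sum_\iota\omega_\iota\,\EE G_\iota\ge\mu(V').
\end{equation}
An element $s\in R_N$ is a linear combination of monomials in $B_\iota$ whose weights are at least $\chi_{\iota,N}(s)$. Hence (\ref{eq3.7}) holds, and Lemma \ref{lemma3.3} gives $\sum_\iota\omega_\iota\tau(\chi_{\iota,N})\le N$. We divide by $N$ and let $N\to\infty$, using (\ref{eq2.3}). By Lemma \ref{lemma2.3} and (\ref{eq3.9}),
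$$1\ge\sum_\iota\omega_\iota\tau(G_\iota)\ge\frac{n+1}{c_{n,\delta}}\,\mu(V').$$
This contradicts (\ref{eq3.8}), and (i) is proved.
\end{proof}

The other two parts come from an extension of the inequality of Ru and Vojta \cite{RV}, which is the case $\delta=1$.

\begin{defi}
Let $L$ be a big divisor and $D$ a nonzero effective divisor on a nonsingular projective variety. We set
$$\beta_\delta(L,D):=\int_0^\infty\Big(1-\delta+\delta\,\frac{\vol(L-tD)}{\vol(L)}\Big)^+dt.$$
\end{defi}

\begin{theorem}\label{thm3.1}
Let $L$ be a big divisor and $D_1,\ldots,D_q$ nonzero effective divisors on a nonsingular projective variety $X$, and let $\varepsilon>0$. Then, for all $P\in X(k,\delta)$ outside a proper Zariski closed set,
$$\sum_{w|S}d_w\max_J\sum_{j\in J}\beta_\delta(L,D_j)\lambda_{D_j,w}(P)\le(1+\varepsilon)h_L(P),$$
where $J$ ranges over the sets of indices for which the $D_j$, $j\in J$, intersect properly.
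\end{theorem}

\begin{proof}[{\bf Proof of Theorem \ref{thm3.1}}]
If not, there is a generic sequence $(P_\nu)$ violating the inequality. We can assume that for each $\iota$ the maximum is attained at a fixed set $J_\iota$, and that $\lambda_{D_j,\iota}(P_\nu)/h_L(P_\nu)$ tends to a limit $c_{\iota,j}\ge0$. Then
\begin{equation}\label{eq3.10}
\sum_\iota\omega_\iota\sum_{j\in J_\iota}c_{\iota,j}\,\beta_\delta(L,D_j)\ge1+\varepsilon.
\end{equation}
Remove from $J_\iota$ the indices with $c_{\iota,j}=0$. The remaining divisors have a common point, since the minimum of their Weil functions is unbounded.

Let $U=H^0(X,NL)$ with $N$ large. Fix $\iota$, and for $\mathbf c\in\RR_{\ge0}^{J_\iota}$ define
$$\chi_{\mathbf c}(s)=\max\{t\mid s\in H^0(X,\mathcal O_X(NL)\otimes\mathcal I(\mathbf c,t))\}.$$
For $s\ne0$ this is finite, as one sees at a common point of the divisors. So $\chi_{\mathbf c}$ is a filtration. For the $j$-th unit vector it is
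$$\ord_{D_j}(s)=\max\{a\in\ZZ\mid\operatorname{div}(s)\ge aD_j\}.$$
By Lemma \ref{lemma2.4}, $\chi_{\mathbf c+\mathbf c'}\ge\chi_{\mathbf c}+\chi_{\mathbf c'}$. Let $\chi_\iota$ be the filtration given by $\mathbf c=(c_{\iota,j})_j$. Repeated use of (\ref{eq2.4}) shows that
\begin{equation}\label{eq3.11}
\tau(\chi_\iota)\ge\sum_{j\in J_\iota}c_{\iota,j}\,\tau(\ord_{D_j}).
\end{equation}

If $\chi_\iota(s)=t$, then $\lambda_{s,w}\ge\min_{\mathbf a}\sum_ja_j\lambda_{D_j,w}-O(1)$, where $\mathbf a$ runs over the finitely many minimal vectors with $\sum_ja_jc_{\iota,j}\ge t$. Hence (\ref{eq3.7}) holds. By Lemma \ref{lemma3.3} and (\ref{eq3.11}),
\begin{equation}\label{eq3.12}
\sum_\iota\omega_\iota\sum_{j\in J_\iota}c_{\iota,j}\,\frac{\tau(\ord_{D_j})}{N}\le1.
\end{equation}
On the other hand, (\ref{eq2.3}) gives
$$\frac{\tau(\ord_{D_j})}{N}=\int_0^\infty\Big(1-\delta+\delta\,\frac{h^0(NL-\lceil Nt\rceil D_j)}{h^0(NL)}\Big)^+dt.$$
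Let $N\to\infty$ through the factorials. The quotient in the integrand tends to $\vol(L-tD_j)/\vol(L)$ for rational $t$. It does so for all $t$, by monotonicity and the continuity of the volume. By Fatou's lemma, (\ref{eq3.12}) contradicts (\ref{eq3.10}).
\end{proof}

\begin{proof}[{\bf Proof of (ii)}]
Blow up $p_1,\ldots,p_q$. Let $E_1,\ldots,E_q$ be the exceptional divisors and $L$ the pull-back of $A$. (If $n=1$, then $E_j=p_j$.) The $E_j$ are disjoint, so they intersect properly.

Vanishing to order $a$ at $p_j$ imposes at most $\binom{a+n-1}{n}$ linear conditions. Hence $\vol(L-tE_j)\ge A^n-t^n$, and
$$\beta_\delta(L,E_j)\ge\int_0^\infty\Big(1-\frac{\delta t^n}{A^n}\Big)^+dt=\frac{n}{n+1}\Big(\frac{A^n}{\delta}\Big)^{1/n}.$$
Since $\lambda_{E_j,w}=\lambda_{p_j,w}+O(1)$, inequality (\ref{eq1.3}) follows from Theorem \ref{thm3.1}. The bounded error is absorbed by Northcott's theorem.
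\end{proof}

\begin{proof}[{\bf Proof of (iii)}]
Any $n$ or fewer ample effective divisors have a common point, and $r>m$. Hence $m\ge n$.

We first balance the divisors as in \cite{Lev09,Aut}. For $\mathbf t$ in the standard simplex of $\RR^r$, put $L_{\mathbf t}=\sum_jt_jD_j$. Send $\mathbf t$ to the point of the simplex proportional to $\big(1/(L_{\mathbf t}^{n-1}\cdot D_j)\big)_j$. By Brouwer's theorem this map has a fixed point. At that point all $t_j$ are positive, and
$$L_{\mathbf t}^{n-1}\cdot t_jD_j=\frac{L_{\mathbf t}^n}{r}<\frac{L_{\mathbf t}^n}{2\delta m}.$$
We approximate the $t_j$ by rational numbers and replace the $D_j$ by suitable positive multiples, which does not affect integrality. We can thus assume that $D^{n-1}\cdot D_j<D^n/(2\delta m)$ for all $j$.

By Siu's inequality \cite[Section 2.2]{Laz}, $\vol(D-tD_j)\ge D^n-nt\,D^{n-1}\cdot D_j$. Therefore
$$\beta:=\min_j\beta_\delta(D,D_j)\ge\min_j\frac{D^n}{2\delta n\,D^{n-1}\cdot D_j}>\frac mn.$$
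At each $w|S$, all but the $m$ largest of the numbers $\lambda_{D_j,w}(P)$ are bounded. So the $n$ largest have sum at least $\frac nm\lambda_{D,w}(P)-O(1)$, and the corresponding divisors intersect properly. Theorem \ref{thm3.1} with $L=D$ gives
$$\frac{n\beta}{m}\,m_S(D,P)\le(1+\varepsilon)h_D(P)+O(1)$$
outside a proper Zariski closed set. Take $\varepsilon<n\beta/m-1$. By Northcott's theorem, a $(D,S)$-integral subset of $X(k,\delta)$ has only finitely many points outside this closed set. This proves the first assertion.

Now let $n=2$, and suppose that such a subset is infinite. Then infinitely many of its points lie on an irreducible curve not contained in $D$. Let $C$ be the normalization of this curve, and let $p_1,\ldots,p_q$ be the points of $C$ above $D$. We enlarge $k$ so that all of these are defined over $k$.

Each $D_j$ meets the curve, so $q\ge r/m>2\delta$. With $A=p_1+\cdots+p_q$, we obtain an infinite $(A,S)$-integral subset of $C(k,\delta)$. By (ii) applied to $C$, all but finitely many of its points satisfy
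$$h_A(P)\le(2\delta/q+\varepsilon)h_A(P)+O(1).$$
For small $\varepsilon$ this contradicts Northcott's theorem. The proof of the Main Theorem is complete.
\end{proof}

We close with the examples announced in the introduction. Both use the classical device of pulling back rational points by a finite map.

\begin{example}\label{ex3.1}
Let $k=\QQ$ and $S=\{2,\infty\}$. Take distinct $a_1,\ldots,a_{2\delta}\in\QQ$ and put
$$\phi(t)=\prod_{j=1}^\delta\frac{t-a_j}{t-a_{\delta+j}}.$$
The solutions $\alpha$ of $\phi(\alpha)=2^\nu$, $\nu\ge1$, have degree at most $\delta$. By functoriality,
\begin{equation}\label{eq3.13}
\sum_{j=1}^{2\delta}m_S(a_j,\alpha)=2h(2^\nu)+O(1)=2\delta h(\alpha)+O(1).
\end{equation}

Let $P=(1:\alpha:\cdots:\alpha^n)$, so that $h(P)=nh(\alpha)$. A hyperplane contains at most $n$ of these points. Consider the hyperplanes which correspond to the polynomials $(t-a_j)^i$, $0\le i\le n$. For fixed $j$ they are linearly independent, and their Weil functions at $P$ are at least $i\lambda_{a_j,w}(\alpha)-O(1)$. At each place, at most one of the $\lambda_{a_j,w}(\alpha)$ is large. By (\ref{eq3.13}), the left-hand side of (\ref{eq1.2}) is at least $\delta(n+1)h(P)-O(1)$. The best constant in (i) therefore lies between $\delta(n+1)$ and $c_{n,\delta}\le2\delta n$.

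Next, embed $\PP^1$ as a line in $\PP^2$, and draw $m\ge2$ general lines through each $a_j$. No point lies on more than $m$ of these $2\delta m$ lines. By (\ref{eq3.13}), the points $\alpha$ form an infinite integral set in their complement. So the finiteness in (iii) fails for $r=2\delta m$.
\end{example}

\begin{example}\label{ex3.2}
Let $eA$ be very ample and let $\delta=e^nA^n$. A general projection gives a finite morphism $\phi:X\to\PP^n$ of degree $\delta$ with $\phi^*\mathcal O(1)=\mathcal O(eA)$. Choose coordinates such that $\phi$ is \'etale above the coordinate points $o_0,\ldots,o_n$. Let the $p_j$ be all the preimages of these points, and enlarge $k$ so that they are rational.

Let $\ell_0,\ldots,\ell_n$ be distinct primes, and let $S$ contain the places above them. For large $T$, choose integers $b_i$ with $T\le\ell_i^{b_i}<\ell_iT$ and integers $1\le u_i\le\log T$, and set
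$$Q=(u_0\ell_0^{-b_0}:\cdots:u_n\ell_n^{-b_n}).$$
The $u_i$ can be chosen so that $Q$ avoids any given hypersurface. Clearing denominators, we see that $h(Q)\le(n+o(1))\log T$. The places above $\ell_i$ give $m_S(o_i,Q)\ge(1-o(1))\log T$. Any $P\in\phi^{-1}(Q)$ belongs to $X(k,\delta)$, and $h(Q)=eh_A(P)+O(1)$. Hence
$$\sum_jm_S(p_j,P)=\sum_{i=0}^nm_S(o_i,Q)+O(1)\ge\Big(\frac{n+1}{n}\,e-o(1)\Big)h_A(P)$$
along a generic sequence. Since $e=(\delta/A^n)^{1/n}$, the constant in (\ref{eq1.3}) cannot be lowered.
\end{example}

\end{document}
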